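\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assump}{Assumption}
\renewcommand{\theassump}{A\arabic{assump}}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Feas}{\mathrm{Feas}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\row}{row}

\title{\bf The Complexity of Approximating Matrix Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rigidity of a matrix is the least number of entries that must be changed to bring its rank down to a given value. It is a basic quantity in circuit complexity and the objective of robust principal component analysis. Its exact computation is known to be NP-hard, but this neither classifies the problem over infinite fields nor rules out good approximations. In this paper, we show that approximating rigidity is as hard as deciding whether a system of polynomial equations has a solution in the underlying field. The reduction is randomized, and applies to every finite field and every field of characteristic zero. For any fixed $\delta>0$, it is hard to tell whether a nonsingular $n\times n$ matrix can be brought to rank $n/2$ by changing its diagonal, or needs more than $n^{2-\delta}$ changes. The trivial approximation for nonsingular matrices is therefore essentially optimal. Real rigidity is $\exists\R$-complete under randomized reductions, and rational rigidity is computable if and only if Hilbert's tenth problem over $\Q$ is decidable. We also show that a quadratic field extension can lower rigidity from order $n^2$ to order $n$.
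\end{abstract}

\noindent{\it Keywords:} Existential theory of the reals; Hardness of approximation; Matrix completion; Sparse plus low-rank decomposition.

\section{Introduction}
\label{sec:intro}

Decompositions of a matrix into a low-rank part and a sparse part arise in complexity theory, statistics and signal processing. The rigidity $R_A(r)$ of a matrix $A$ is the smallest possible number of nonzero entries in the sparse part when the other part has rank at most $r$. \citet{Valiant} showed that sufficiently rigid matrices have no linear circuits of linear size and logarithmic depth. In data analysis, the same quantity counts the gross errors needed to reconcile the observations with $r$ latent factors, and convex programs recover the decomposition under incoherence conditions \citep{Candes,Chandra}. In both settings, one would like to know how well rigidity can be computed for an arbitrary input.

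\citet{MS} studied the complexity of this problem, and \citet{Fomin} studied its parameterized complexity. Over a finite field the decision problem is in NP. Over the reals it belongs to $\exists\R$, the class of problems that reduce to the solvability of real polynomial equations. Over the rationals it is not known to be decidable. \citet{GV} proved NP-hardness of the exact problem already for $r=1$, while \citet{BKW} gave a polynomial-time approximation algorithm that exceeds the target rank by a logarithmic factor. These results leave two questions open. One is the precise complexity of rigidity over $\R$ and $\Q$. The other is whether an efficient algorithm can at least separate very rigid matrices from very non-rigid ones when $r$ is proportional to the dimension.

More is understood when the positions that may be changed are prescribed. Minimizing the rank of a matrix with variable entries is as hard as solving polynomial equations \citep{BFS,Shitov}, and \citet{TVZ} proved NP-hardness for decompositions of a symmetric matrix into a diagonal and a low-rank part. Such reductions do not apply directly to rigidity. When every entry may be changed, one can alter the entries that encode the equations, and a few such alterations may make an unsolvable system solvable.

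In this paper, we remove this obstacle by a random change of basis. It preserves the effect of diagonal changes, and it prevents all other changes from doing appreciably better unless they are very numerous. This leads to three results, which to our knowledge are new. First, rigidity over a finite field or a field of characteristic zero is equivalent, under randomized reductions, to solving polynomial equations over that field. Second, the hardness persists for approximation within $n^{1-\delta}$ on nonsingular matrices, where a factor of $n/2$ is trivial. The problem stays NP-hard even when the target rank is relaxed by a small constant factor. Third, the rigidity of a nonsingular matrix can depend on the field by a factor of order $n$, which is the largest possible order. The separation obtained by \citet{BK} is a factor of $3/2-o(1)$.

Section \ref{sec:method} presents the random construction and the reduction. Section \ref{sec:hard} gives the consequences for approximation, and Section \ref{sec:field} treats the dependence on the field. Section \ref{sec:discuss} discusses limitations. The proofs of the results in Section \ref{sec:method} are in the supplementary material at the end of the paper.

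\section{Method}
\label{sec:method}

\subsection{Preliminary}
\label{sec:pre}

Let $\F$ be a field, and let $\|E\|_0$ be the number of nonzero entries of a matrix $E$. For $A\in\F^{n\times n}$ and $r\ge 0$, define
\[
R^{\F}_A(r)=\min\{\|E\|_0:\ E\in\F^{n\times n},\ \rank(A+E)\le r\}.
\]
For $M\in\F^{m\times m}$, the least rank attainable by changing the diagonal is
\[
\mu_{\F}(M)=\min_{x\in\F^m}\rank\{M+\diag(x)\}.
\]
We drop $\F$ from the notation when it is clear. If $A$ is nonsingular and $r\le n$ is an integer, then
\begin{equation}
\label{eq:trivial}
n-r\le R_A(r)\le (n-r)^2 .
\end{equation}
The lower bound holds because one change lowers the rank by at most one. For the upper bound, choose an invertible $r\times r$ submatrix and change the complementary block so that the Schur complement vanishes.

The problem $\Feas(\F)$ asks whether a given system of polynomial equations with integer coefficients has a solution over $\F$. It is NP-complete for each finite field. For $\F=\R$ it defines $\exists\R$, and for $\F=\Q$ it is Hilbert's tenth problem over the rationals.

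\subsection{Random lifting}
\label{sec:lift}

Let $M\in\F^{m\times m}$, let $U_1,\ldots,U_m$ be invertible $t\times t$ matrices, and put $n=mt$. With $U=\diag(U_1,\ldots,U_m)$, define the lift of $M$ by
\begin{equation}
\label{eq:lift}
A=U^{-1}(M\otimes I_t)U .
\end{equation}
Its $(a,b)$ block is $M_{ab}U_a^{-1}U_b$. We work under the following assumptions, in which $j$ is a tolerance parameter.

\begin{assump}
\label{a1}
The field $\F$ is finite or has characteristic zero.
\end{assump}

\begin{assump}
\label{a2}
The positive integers $m,t,j$ satisfy $8m\le j\le t$ and $8t\le j^2$.
\end{assump}

Over a finite field, we draw the $U_a$ independently and uniformly from the invertible matrices. In characteristic zero, we draw their entries independently and uniformly from $\{1,\ldots,2^{\kappa n^4}\}$, where $\kappa$ is a sufficiently large absolute integer constant. If a singular $U_a$ occurs, we use $U=I_n$.

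The matrix $\diag(x)\otimes I_t$ commutes with $U$. Every diagonal change of $M$ therefore lifts to a diagonal change of $A$. A change of an off-diagonal entry of $M$ lifts to a multiple of $U_a^{-1}U_b$, which is typically dense. This observation alone is not enough, since a change of $A$ need not be the lift of anything and may be chosen after seeing $U$. Theorem \ref{thm:lift} covers all sparse changes at once.

\begin{theorem}
\label{thm:lift}
Under Assumptions \ref{a1} and \ref{a2}, the random lift \eqref{eq:lift} has the following properties.
\begin{enumerate}
\item[(i)] There is always a diagonal matrix $E$ with $\rank(A+E)=t\mu(M)$.
\item[(ii)] With probability at least $1-2^{-t}$, every $E\in\F^{n\times n}$ with $\|E\|_0\le j^4/(36n^2)$ satisfies
\[
\rank(A+E)\ge t\mu(M)-2mj .
\]
\end{enumerate}
\end{theorem}

The proof is in Section \ref{supp:lift}. We split the rows of $U(A+E)$ into $t$ groups of $m$ rows, which are independent when $E$ is fixed. Unless a very unlikely event occurs, nearly all the loss of rank is explained by a single space $C\subseteq\F^m$ of linear relations shared by the groups. From $C$ we read off a diagonal change of $M$, with entries in $\F$, that performs as well as $E$. The unlikely event has probability exponentially small in $j^2$ over a finite field, and imposes $j^2$ algebraic conditions in characteristic zero. This leaves room to let $E$ vary.

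\subsection{Reduction}
\label{sec:red}

We next express polynomial equations through $\mu(M)$. A system in the variables $x_1,y_1,\ldots,x_p,y_p$ is in \emph{normal form} if its equations are
\begin{equation}
\label{eq:normal}
f_e=\gamma_e+\sum_{i\in I_e}\alpha_{ei}z_{ei}=0,\qquad z_{ei}\in\{x_i,\ y_i,\ x_iy_i\},\qquad e=1,\ldots,k,
\end{equation}
where $I_e\subseteq\{1,\ldots,p\}$. Two distinct equations are \emph{adjacent} if their sets $I_e$ intersect.

Any system can be put in normal form in polynomial time, without affecting its solvability over any field containing the coefficients. Introduce a variable for each intermediate value, so that each equation is affine or has the form $x_ax_b=x_c$. For each product, take a new index $i$ and use the three equations $x_i=x_a$, $y_i=x_b$ and $x_iy_i=x_c$.

\begin{proposition}
\label{prop:encode}
Suppose that each equation of \eqref{eq:normal} is adjacent to at most $d$ others. One can construct in polynomial time a matrix $M$ of even order $m$, with $8\le m\le 8\{p+k(d+1)\}$, such that the following hold over every field containing the coefficients.
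\begin{enumerate}
\item[(i)] If the system is solvable, then $\mu(M)=m/2$.
\item[(ii)] If every assignment violates at least $w$ equations, then $\mu(M)\ge m/2+\lceil w/(d+1)\rceil$.
\end{enumerate}
\end{proposition}

The construction, given in Section \ref{supp:encode}, follows the familiar idea of simulating arithmetic by rank conditions \citep{BFS}. Algorithm \ref{alg} combines it with the lift.

\begin{algorithm}[ht]
\caption{Reduction from polynomial equations to rigidity}
\label{alg}
{\bf Input:} A system in normal form, and a fixed $\delta\in(0,1)$.
\begin{algorithmic}[1]
\State Construct the matrix $M$ of Proposition \ref{prop:encode}, of order $m$.
\State Set $b=\lceil 15/\delta\rceil$, $t=m^b$ and $n=mt$.
\State Draw $U$ and form the lift \eqref{eq:lift}. In characteristic zero, multiply it by a nonzero integer that clears the denominators.
\State For $l=1,\ldots,n$, add $0$ or $1$ to the $l$th diagonal entry so that the leading principal minor of order $l$ is nonzero. Output the resulting matrix $A$.
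\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{thm:main}
Fix $\delta\in(0,1)$ and a field $\F$ satisfying Assumption \ref{a1}. There is a randomized polynomial-time reduction from $\Feas(\F)$ that outputs a nonsingular matrix $A$ of even order $n$, with integer entries in characteristic zero, such that:
\begin{enumerate}
\item[(i)] if the input is solvable, then changing the diagonal of $A$ brings its rank to $n/2$, so $R_A(n/2)\le n$;
\item[(ii)] if it is not, then with probability at least $3/4$,
\[
R_A\big(n/2+n^{1-\delta}\big)>n^{2-\delta}.
\]
\end{enumerate}
There is also such a reduction from {\rm 3SAT} in which the conclusion of (ii) is
\[
R_A\big((1/2+\varepsilon)n\big)>n^{2-\delta},
\]
where $\varepsilon>0$ is a constant independent of $\F$ and $\delta$.
\end{theorem}

Section \ref{supp:main} contains the proof. Only the last assertion uses the PCP theorem.

\begin{remark}
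Choosing $U$ deterministically appears difficult. For a fixed $M$ with $\mu(M)>0$, and $j$ a small constant multiple of $t$, the matrices in Theorem \ref{thm:lift}(ii) have rigidity of order $n^2$ at rank proportional to $n$. A deterministic polynomial-time choice would thus solve the explicit construction problem of \citet{Valiant}.
\end{remark}

\section{Hardness of Approximation}
\label{sec:hard}

\subsection{High rank case}

An approximation of $R_A(r)$ within a factor $\lambda$ is a number between $R_A(r)$ and $\lambda R_A(r)$. By \eqref{eq:trivial}, the number $n^2/4$ approximates $R_A(n/2)$ within a factor $n/2$ for every nonsingular $A$ of even order. No fixed power of $n$ can be saved without solving polynomial equations.

\begin{corollary}
\label{cor:complete}
Fix $\delta\in(0,1)$, and let Assumption \ref{a1} hold, with integer input matrices in characteristic zero. The following tasks are equivalent under randomized polynomial-time Turing reductions:
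\begin{enumerate}
\item[(a)] deciding $\Feas(\F)$;
\item[(b)] deciding whether $R_A(r)\le s$, given $A$, $r$ and $s$;
\item[(c)] approximating $R_A(n/2)$ within $n^{1-\delta}$ for nonsingular $A$ of even order $n$.
\end{enumerate}
Over $\R$, problem (b) is $\exists\R$-complete under randomized many-one reductions. Over $\Q$, each of (b) and (c) admits an algorithm if and only if Hilbert's tenth problem over $\Q$ is decidable.
\end{corollary}

\begin{proof}
An approximation as in (c) is at most $n^{2-\delta}$ in case (i) of Theorem \ref{thm:main}, and exceeds $n^{2-\delta}$ on the event in case (ii). Thus (a) reduces to (c). Taking $r=n/2$ and $s=n$ gives a many-one reduction from (a) to (b). Binary search reduces (c) to (b).

To reduce (b) to (a), write $A+E=PQ$ with unknown matrices $P$ and $Q$ of sizes $n\times r$ and $r\times n$. Add the equations $z_{ab}^2=z_{ab}$ and $(1-z_{ab})E_{ab}=0$. A Boolean circuit of polynomial size checks that at most $s$ of the $z_{ab}$ equal one, and its gates can be written as polynomial equations.

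For the statement on decidability, the randomness can be removed by trying every random string.
\end{proof}

\subsection{Low rank case}

In robust principal component analysis, the rank is usually much smaller than the dimension. Let $J$ be the all-ones matrix of order $\ell$. Then
\begin{equation}
\label{eq:dup}
R_{A\otimes J}(r)=\ell^2R_A(r).
\end{equation}
The upper bound follows by using $E\otimes J$. For the lower bound, keep one uniformly random copy of each row and each column. This leaves a copy of $A$ that contains, in expectation, a fraction $\ell^{-2}$ of the changes.

We may take $\ell$ to be any fixed power of $n$ in Theorem \ref{thm:main}. Hence, for any fixed $\theta>0$, it is NP-hard under randomized reductions to distinguish the following two cases for a matrix of order $n'$ and a target rank $r\le(n')^{\theta}$. In the first, the matrix has rank $r$ after changing at most a fraction $1/(2r)$ of each row and column. In the second, every matrix of rank at most $(1+2\varepsilon)r$ differs from it in more than a fraction $(2r)^{-\delta}$ of the entries.

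\section{Dependence on the Field}
\label{sec:field}

\citet{BK} showed that allowing the changes to lie in an extension field can lower the rigidity of a rational matrix by a factor $3/2-o(1)$. Applying the lift to a single fixed equation gives a factor of order $n$, together with a gap in the rank.

\begin{corollary}
\label{cor:field}
Let $\F$ satisfy Assumption \ref{a1}, and let $\K$ be a proper algebraic extension of $\F$. There are constants $c,\eta>0$ and, for infinitely many $n$, nonsingular matrices $A\in\F^{n\times n}$ with
\[
R^{\K}_A(n/2)\le n
\qquad\text{and}\qquad
R^{\F}_A\big((1/2+\eta)n\big)\ge cn^2 .
\]
For $\Q\subset\Q(\sqrt2)$ and for $\R\subset\mathbb{C}$, the matrices can be taken to have integer entries.
\end{corollary}

\begin{proof}
The minimal polynomial of an element of $\K\setminus\F$ has a root in $\K$ and none in $\F$. Proposition \ref{prop:encode} gives a fixed matrix $M$ over $\F$ with $\mu_{\K}(M)=m/2$ and $\mu_{\F}(M)\ge m/2+1$. Let $j$ be large and put $t=4mj$, so that Assumption \ref{a2} holds. Choose a lift with property (ii) of Theorem \ref{thm:lift} over $\F$.

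Any $j^4/(36n^2)=n^2/(9216m^8)$ or fewer changes over $\F$ leave the rank at least $n/2+n/(2m)$. Over $\K$, the optimal diagonal change of $M$ lifts to one that gives rank $n/2$. Step 4 of Algorithm \ref{alg} makes the matrix nonsingular by at most $n$ diagonal changes. We may therefore take $\eta=1/(4m)$ and any $c<1/(9216m^8)$. For the last assertion, use $x^2-2$ or $x^2+1$ and clear denominators.
\end{proof}

By \eqref{eq:trivial}, the orders $n$ and $n^2$ are the extremes for nonsingular matrices at rank $n/2$.

\section{Discussion}
\label{sec:discuss}

We have classified the complexity of matrix rigidity over finite fields and in characteristic zero, up to randomized reductions. For nonsingular matrices and target rank $n/2$, approximation within $n^{1-\delta}$ is as hard as exact computation. Over the reals, even such a coarse estimate carries the full difficulty of $\exists\R$.

Our reductions are randomized, with error only on unsolvable inputs. We do not prove completeness of the exact problem under deterministic reductions. The gap in the rank is also limited: it is a small constant factor for NP-hardness, and an additive $n^{1-\delta}$ for hardness with respect to $\Feas(\F)$.

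It would be of interest to obtain the same hardness when the non-rigid matrices can be brought to rank $o(n)$. Our results do not reach this range. For the same reason, Corollary \ref{cor:field} does not give a family that is rigid in Valiant's asymptotic sense over one field and not over an extension.

\bigskip
\begin{center}
{\large\bf SUPPLEMENTARY MATERIALS}
\end{center}
\appendix

\section{Proof of Theorem \ref{thm:lift}}
\label{supp:lift}

Part (i) follows from
\[
A+\diag(x)\otimes I_t=U^{-1}\big[\{M+\diag(x)\}\otimes I_t\big]U .
\]
For part (ii), put $s=\lfloor j^4/(36n^2)\rfloor$. All vectors in this section are row vectors, and $\row(T)$ is the row space of $T$. We view $\F^n$ as $m$ blocks of $t$ coordinates. For any $E$,
\begin{equation}
\label{eq:linear}
\rank(A+E)=\rank\{(M\otimes I_t)U+UE\}.
\end{equation}

For $1\le i\le t$, let $u_i\in\F^n$ be the concatenation of the $i$th rows of $U_1,\ldots,U_m$. For $c\in\F^m$, define
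\[
\Lambda(c)=\diag(c)\otimes I_t,\qquad T_c=\Lambda(cM)+\Lambda(c)E .
\]
The matrix $T_c$ is linear in $c$ and does not involve $U$. Index the rows of the matrix on the right of \eqref{eq:linear} by $(a,i)$, where $a$ is the block. For fixed $i$, the combination of the rows $(a,i)$ with coefficients $c_a$ is $u_iT_c$.

For a subspace $C\subseteq\F^m$ and $0\le i\le t$, let
\[
V_C=\sum_{c\in C}\row(T_c),\qquad
W_i^C=V_C+\operatorname{span}\{u_lT_c:\ l\le i,\ c\in\F^m\}.
\]
In particular, $\rank(A+E)=\dim W_t^{\{0\}}$.

\subsection{Two deterministic lemmas}

The expression in the first lemma has the form familiar from Rado's theorem on independent transversals \citep{Rado}, although we do not use that theorem.

\begin{lemma}
\label{lem:decode}
For every $E$ and every subspace $C\subseteq\F^m$,
\[
\dim V_C+(m-\dim C)t\ge t\mu(M).
\]
\end{lemma}

\begin{proof}
Let $B$ be the set of indices $a$ for which some $c\in C$ has $c_a=0$ and $(cM)_a\ne0$. For such $a$ and $c$, the $a$th block row of $\Lambda(c)E$ is zero. The $a$th block row of $T_c$ therefore spans the $a$th coordinate block of $\F^n$. It follows that $\dim V_C\ge |B|t$.

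If $a\notin B$, the functional $c\mapsto(cM)_a$ on $C$ vanishes on the kernel of $c\mapsto c_a$. Hence there is $x_a\in\F$ with $(cM)_a+c_ax_a=0$ for all $c\in C$. Set $x_a=0$ for $a\in B$. The columns of $M+\diag(x)$ outside $B$ are annihilated by $C$, so they span a space of dimension at most $m-\dim C$. Thus $\mu(M)\le m-\dim C+|B|$, and the lemma follows.
\end{proof}

Call a step $i\in\{1,\ldots,t\}$ \emph{exceptional} for $(E,C)$ if there is a witness $c\in\F^m$ such that
\begin{equation}
\label{eq:exc}
\dim\{\row(T_c)+W_{i-1}^C\}-\dim W_{i-1}^C\ge j
\qquad\text{and}\qquad u_iT_c\in W_{i-1}^C .
\end{equation}

\begin{lemma}
\label{lem:steps}
Fix $E$. If every subspace $C$ has fewer than $j$ exceptional steps, then $\rank(A+E)\ge t\mu(M)-2mj$.
\end{lemma}

\begin{proof}
Start with $C=\{0\}$. As long as some $c\notin C$ satisfies
\[
\dim\{\row(T_c)+W_t^C\}-\dim W_t^C<j,
\]
replace $C$ by $C+\F c$. By linearity in $c$, this replaces $W_t^C$ by $W_t^C+\row(T_c)$. There are at most $m$ replacements, so the final $C$ satisfies
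\begin{equation}
\label{eq:upper}
\dim W_t^C\le\rank(A+E)+mj .
\end{equation}

For this $C$, every $c\notin C$ satisfies the first condition of \eqref{eq:exc} at every step, because $W_{i-1}^C\subseteq W_t^C$. At a step that is not exceptional, the linear map $c\mapsto u_iT_c+W_{i-1}^C$ therefore has kernel exactly $C$. At such a step, $\dim W_i^C-\dim W_{i-1}^C=m-\dim C$. Since $W_0^C=V_C$, Lemma \ref{lem:decode} gives
\[
\dim W_t^C\ge\dim V_C+(m-\dim C)(t-j)\ge t\mu(M)-mj .
\]
Combining this with \eqref{eq:upper} proves the claim.
\end{proof}

Call $U$ \emph{bad} if some pair $(E,C)$ with $\|E\|_0\le s$ has at least $j$ exceptional steps. This definition makes sense for singular $U_a$ as well. By Lemma \ref{lem:steps}, it remains to bound the probability that $U$ is bad.

\subsection{Finite fields}

Let $|\F|=q$. First take $u_1,\ldots,u_t$ independent and uniform in $\F^n$, and fix $E$ and $C$. The space $W_{i-1}^C$ is determined by $u_1,\ldots,u_{i-1}$. If $c$ satisfies the first condition of \eqref{eq:exc}, then $u\mapsto uT_c+W_{i-1}^C$ has rank at least $j$, so the second condition has conditional probability at most $q^{-j}$. There are $q^m$ choices of $c$. Thus any $j$ specified steps are all exceptional with probability at most $q^{(m-j)j}$.

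There are at most $2^t$ sets of steps and at most $q^{m^2}$ subspaces $C$. For $s\ge1$, the number of matrices $E$ is at most
\[
(en^2/s)^sq^s\le q^{s\log_2(2en^2/s)}\le q^{3n\sqrt s}\le q^{j^2/2},
\]
where we used $\log_2 y\le1.1\sqrt y$. The final bound also holds for $s=0$.

A uniform square matrix over $\F$ is invertible with probability greater than $1/4$. Conditioning on the invertibility of all $U_a$ gives the distribution in the theorem, and multiplies probabilities by at most $4^m\le q^{2m}$. Hence
\[
\Pr(U\text{ is bad})\le q^{\,2m+m^2+t+mj-j^2/2}.
\]
By Assumption \ref{a2}, we have $2m+m^2\le3j^2/64$, $t\le j^2/8$ and $mj\le j^2/8$. The exponent is at most $-j^2/8\le-t$, as required.

\subsection{Characteristic zero}

Here $E$ and $C$ range over infinite sets. We show that all bad $U$ are zeros of one nonzero polynomial of controlled degree in the $\nu=nt$ coordinates of $u_1,\ldots,u_t$.

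Suppose that $U$ is bad. Choose a set of $s$ positions containing the support of $E$, a list of $m$ vectors spanning $C$, and $j$ exceptional steps with their witnesses. Let $\theta$ list the $s$ chosen entries of $E$ and the coordinates of the spanning vectors and witnesses. Since $j\le n$, its length is
\begin{equation}
\label{eq:params}
s+m^2+mj\le j^2(1/36+1/64+1/8)<j^2 .
\end{equation}

Consider a chosen step $i$ with witness $c$. The space $W_{i-1}^C$ is generated by the rows of $T_{c'}$ for the $m$ spanning vectors $c'$, together with the vectors $u_lT_{c'}$ for $l<i$ and $c'$ in the standard basis. These are at most $mn+n$ vectors. Their entries, and those of $T_c$, are polynomials of degree at most two in $(\theta,u_1,\ldots,u_{i-1})$.

Select a basis of $W_{i-1}^C$ from these generators and arrange it as the rows of a matrix $G$. By \eqref{eq:exc}, there is a set $S$ of $j$ rows of $T_c$ that are independent modulo $W_{i-1}^C$. Stack these rows on $G$, and select columns that give an invertible square matrix, of order at most $n$. The second condition of \eqref{eq:exc} says that, for some vector $\lambda$,
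\[
u_{i,S}(T_c)_S-\lambda G=-u_{i,S^c}(T_c)_{S^c}.
\]
Apply Cramer's rule on the selected columns. It expresses the $j$ coordinates $u_{i,S}$ as rational functions of $\theta$, of $u_1,\ldots,u_{i-1}$ and of $u_{i,S^c}$. The numerators have degree at most $2n+1$. The common denominator has degree at most $2n$ and is nonzero at the point under consideration.

Substitute these expressions in the order of the $j$ steps. This eliminates $j^2$ coordinates of $U$. By \eqref{eq:params}, the remaining coordinates and $\theta$ together form a list $\xi$ of at most $\nu-1$ parameters, and
\begin{equation}
\label{eq:image}
(u_1,\ldots,u_t)=\big(\phi_1(\xi),\ldots,\phi_\nu(\xi)\big)/\phi_0(\xi),\qquad \phi_0(\xi)\ne0 .
\end{equation}
The polynomials $\phi_l$ have degree at most $D=(2n+1)^j$. They depend only on $M$ and on the selected sets of positions, steps, generators, rows and columns. There are $2^{O(n^3)}$ such selections.

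For each selection, we find a polynomial vanishing on \eqref{eq:image} by the standard count of coefficients, which \citet{KV} also use to obtain equations for non-rigid matrices. Put $N=(2\nu D)^\nu$. The polynomials $P$ in $\nu$ variables with degree less than $N$ in each variable form a space of dimension $N^\nu$. The linear map
\[
P\longmapsto\phi_0^{\nu N}P(\phi_1/\phi_0,\ldots,\phi_\nu/\phi_0)
\]
takes values in the polynomials of degree at most $\nu ND$ in at most $\nu-1$ variables. That space has dimension at most $(2\nu ND)^{\nu-1}<N^\nu$. Hence some nonzero $P$, of degree at most $\nu N$, lies in the kernel and vanishes at every point of the form \eqref{eq:image}.

Multiply these polynomials over all selections, and also by $\prod_a\det U_a$. The product is nonzero, has degree $2^{O(n^4)}$, and vanishes whenever $U$ is bad or singular. A nonzero polynomial of degree $h$ vanishes at a uniform point of $\Omega^\nu$ with probability at most $h/|\Omega|$, for any finite $\Omega\subseteq\F$ \citep{Schwartz}. With $\Omega=\{1,\ldots,2^{\kappa n^4}\}$ and $\kappa$ large enough, this probability is at most $2^{-t}$. The proof of Theorem \ref{thm:lift} is complete. \qed

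\section{Proof of Proposition \ref{prop:encode}}
\label{supp:encode}

Add one new index for each ordered pair $(e,e')$ of adjacent equations. If necessary, add unused indices so that the total number $p'$ of indices is at least $k$. Then $p'\le p+k(d+1)$.

Define $P_1,P_2$ of size $k\times p'$ and $Q_1,Q_2$ of size $p'\times k$ as follows. For $i\in I_e$, set
\[
\begin{array}{lll}
(P_1)_{ei}=\alpha_{ei}, & (Q_1)_{ie}=1, & \text{if } z_{ei}=x_i,\\
(P_2)_{ei}=\alpha_{ei}, & (Q_2)_{ie}=1, & \text{if } z_{ei}=y_i,\\
(P_2)_{ei}=\alpha_{ei}, & (Q_1)_{ie}=1, & \text{if } z_{ei}=x_iy_i.
\end{array}
\]
For the new index $i$ of a pair $(e,e')$, set $(P_1)_{ei}=(Q_1)_{ie'}=1$. All other entries are zero. With $X=\diag(x)$, $Y=\diag(y)$ and $\Gamma=\diag(\gamma)$, let
\[
H(x,y)=\Gamma+P_1XQ_1+P_2Y(XQ_1+Q_2).
\]
Then $H_{ee}=f_e$, and $H_{ee'}=0$ for distinct nonadjacent equations. For an adjacent pair, the corresponding new variable $x_i$ is added to $H_{ee'}$ and appears in no other entry.

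If the system is solvable, we can extend a solution by choosing the new variables to cancel the off-diagonal entries. This gives $H=0$. If an assignment violates at least $w$ equations, a greedy choice gives at least $\lceil w/(d+1)\rceil$ violated equations that are pairwise nonadjacent. They index a nonsingular diagonal submatrix of $H$, so $\rank H\ge\lceil w/(d+1)\rceil$.

Now consider the following homogeneous linear system in column vectors $v$ of length $k$ and $g,h,g',h'$ of length $p'$:
\begin{gather*}
g-Q_1v=0,\qquad h-Xg=0,\qquad g'-h-Q_2v=0,\qquad h'-Yg'=0,\\
\Gamma v+P_1h+P_2h'=0 .
\end{gather*}
The first four equations determine $g,h,g',h'$ from $v$, and the last then reads $Hv=0$. The coefficient matrix $L(x,y)$, of order $4p'+k$, therefore has rank $4p'+\rank H(x,y)$.

Each of the $2p'$ variables occurs in exactly one entry of $L$, and these entries lie in distinct rows and columns. After permuting rows and columns, we can write $L$ as on the left below, with constant blocks $L_{ab}$. Define $M_0$ as on the right:
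\[
L=\begin{pmatrix}L_{11}-\diag(x,y)&L_{12}\\ L_{21}&L_{22}\end{pmatrix},
\qquad
M_0=\begin{pmatrix}L_{11}&L_{12}&0\\0&0&0\\L_{21}&L_{22}&0\end{pmatrix}.
\]
The diagonal blocks of $M_0$ have orders $2p'$, $2p'+k$ and $2p'+k$. Its order is $6p'+2k\le8p'$. Append zero rows and columns to obtain $M$ of order $m=8p'$.

After any diagonal change of $M$, block rows one and three and block columns one and two form a matrix $L(x,y)$. Conversely, changing only the first diagonal block produces any given $L(x,y)$ bordered by zeros. Hence
\[
\mu(M)=\min_{x,y}\rank L(x,y)=m/2+\min_{x,y}\rank H(x,y),
\]
which proves both claims. \qed

\section{Proof of Theorem \ref{thm:main}}
\label{supp:main}

Put the input in normal form and run Algorithm \ref{alg}. Step 4 is possible because the $l$th leading minor is an affine function of the $l$th diagonal entry, whose slope is the preceding nonzero minor. For fixed $\delta$, all dimensions and bit lengths are polynomial in the input size. Over a finite field, we draw $U$ by rejection sampling with a polynomial cutoff, and use $U=I_n$ if this fails. The cutoff can be chosen so that failure has probability at most $1/8$.

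If the system is solvable, Proposition \ref{prop:encode}(i) and Theorem \ref{thm:lift}(i) give a diagonal change of the lift that brings its rank to $n/2$. This property survives scaling and Step 4, which proves (i).

Otherwise $g=\mu(M)-m/2\ge1$. Take $j=m^{b-2}$. Since $m\ge8$ and $b\ge15$, Assumption \ref{a2} holds, and
\[
2mj=\frac{2t}{m}\le\frac t4,\qquad \frac{j^4}{36n^2}=\frac{n^2}{36m^{12}} .
\]
Moreover, $n^\delta\ge m^{15}\ge512m^{12}$. It follows that
\[
n^{2-\delta}+n\le2n^{2-\delta}\le\frac{n^2}{36m^{12}} .
\]
Step 4 changes at most $n$ entries. By Theorem \ref{thm:lift}(ii), with probability at least $3/4$, every change of at most $n^{2-\delta}$ entries of the output leaves its rank at least $n/2+gt-t/4$. In particular,
\begin{equation}
\label{eq:final}
R_A\Big(\frac n2+\frac{gn}{2m}\Big)>n^{2-\delta}.
\end{equation}
Since $g\ge1$ and $2m\le n^\delta$, this proves (ii).

For the last assertion, we use the following form of the PCP theorem \citep{ALMSS,Feige}. There is $\varepsilon_0>0$ such that it is NP-hard to distinguish satisfiable formulas from formulas in which every assignment violates at least a fraction $\varepsilon_0$ of the clauses. This holds when each clause has three literals on distinct variables and each variable occurs in five clauses.

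Take such a formula with $\ell$ clauses, and represent its $a$th variable by $x_a$. Associate $1-x_a$ with the positive literal and $x_a$ with the negative literal. For a clause with associated expressions $h_1,h_2,h_3$, take two new indices $i,i'$ and write
\[
x_i=h_1,\qquad y_i=h_2,\qquad x_{i'}=x_iy_i,\qquad y_{i'}=h_3,\qquad x_{i'}y_{i'}=0 .
\]
The resulting system is in normal form, with $p\le3\ell$ and $k=5\ell$. Each equation involves at most two indices and each index occurs in at most five equations, so $d\le8$ and $m\le384\ell$.

A satisfying truth assignment gives a solution. Conversely, given any assignment over $\F$, declare the $a$th variable true exactly when $x_a=1$. If the five equations of a clause hold, then $h_1h_2h_3=0$, and the clause is satisfied. In the unsatisfiable case, every assignment therefore violates at least $\varepsilon_0\ell$ equations. Proposition \ref{prop:encode}(ii) gives $g\ge\varepsilon_0\ell/9\ge\varepsilon_0m/3456$, and \eqref{eq:final} proves the claim with $\varepsilon=\varepsilon_0/6912$. \qed

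\end{document}
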